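\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{prolongationConjecture}{Prolongation Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\begin{document}
\title[The prolongation conjecture]
{Macaulay's bound and\\ the prolongation conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Prolongation Conjecture of Bryant, Chern, Gardner,
Goldschmidt and Griffiths: every reduced prolongation sequence of a real
analytic exterior differential system is eventually involutive. The proof
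uses only the dimensions of the manifolds in the sequence. It therefore
applies to smooth systems also, and it supplies a sharp bound depending
only on the numbers of independent and dependent variables.

Two assertions of Cartan follow, with uniform bounds and without
regularity hypotheses. An analytic system that survives a certain number
of prolongations has a solution; and, over a compact set, all solutions
are generically solutions of one of finitely many involutive systems. In
particular, an analytic system with a $C^L$ solution has an analytic one,
where $L$ depends only on the numbers of variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Cartan's prolongation problem}\label{intro}

The Cartan--K\"ahler theorem produces the solutions of an analytic system
of differential equations, provided the system is involutive. \'Elie
Cartan held that the proviso costs nothing: after finitely many
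prolongations, a system either shows itself to be incompatible or breaks
up into involutive systems \cite{Cartan}. The classical proofs follow a
single formal solution through all the prolongations, and assume that
nothing singular happens along it. In this paper we follow a sequence of
integers instead, and no such assumption is needed.

This first section states the problem and our results. Definitions are
recalled in more detail in Sect.\,\ref{prelim}. Theorems, lemmas, etc.,
are referred to by the number of the subsection containing them.

\subsection{Prolongation sequences}\label{sequences}
Let $M$ be a manifold of dimension $n+s$, where $n\ge1$, and let $J^k$
denote the manifold of $k$-jets of its $n$-dimensional submanifolds. An
exterior differential system $\I$ on $M$, with independence condition
$\Omega$, determines the set $V_n(\I,\Omega)\subset J^1$ of its integral
elements. A \emph{solution} is an $n$-dimensional submanifold whose
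tangent spaces lie in this set.

Each $z\in J^{k+1}$ determines an $n$-plane $E(z)$ tangent to $J^k$. The
\emph{prolongation} of a submanifold $S\subset J^k$ is
\[
  S^{(1)}:=\{z\in J^{k+1}\mid E(z)\text{ is tangent to }S\}.
\]
In general $S^{(1)}$ is not a manifold and does not project onto $S$. To
continue, one must select a submanifold of it.

\begin{definition}
A \emph{prolongation sequence} for $(\I,\Omega)$ is a finite or infinite
sequence of non-empty, possibly immersed, submanifolds $S_k\subset J^k$
($k=0,1,2,\ldots$), each of pure dimension, such that
\[
  S_1\subset V_n(\I,\Omega)\quad\text{and}\quad S_{k+1}\subset S_k^{(1)}.
\]
It is \emph{reduced} if every projection $S_{k+1}\to S_k$ is a
submersion. A sequence ending with $S_N$ has \emph{length} $N$.
\end{definition}

\subsection{The conjecture}\label{conjecture}
In their account of the Cartan--Kuranishi theorem, Bryant, Chern,
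Gardner, Goldschmidt and Griffiths put forward a conjecture
\cite[Chapter VI, \S3]{BCG}. We state it in the language above, placing
no restriction on how the submanifolds are selected.

\begin{prolongationConjecture}
Let $(S_k)$ be an infinite reduced prolongation sequence of connected real
analytic manifolds, for a real analytic system. Then, for all sufficiently
large $k$, $S_k$ is involutive and $S_{k+1}$ is open in $S_k^{(1)}$.
\end{prolongationConjecture}

The classical argument starts from points $y_k\in S_k$, each lying over
the preceding one. The annihilators of the symbols at these points form a
graded module, to which Hilbert's basis theorem applies. But submersions
need not be onto, and such points need not exist. When they do exist, the
argument yields involutivity near the $y_k$ only, from an order that may
depend on their choice.

\subsection{The case of two independent variables}\label{two}
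Our method is easily described when $n=2$. Put
\begin{equation}\label{hk}
  h_0:=\dim S_0-n,\qquad h_k:=\dim S_k-\dim S_{k-1}\quad(k\ge1),
\end{equation}
so that $h_k$ counts the derivatives of order $k$ left free by $S_k$.
Divide with remainder: $h_k=a_k(k+1)+b_k$, where $0\le b_k\le k$. We shall
see that the pairs $(a_k,b_k)$ never increase in the lexicographic order,
and that $S_{k+1}$ is involutive whenever
$(a_{k+1},b_{k+1})=(a_k,b_k)$. As $\N^2$ is well-ordered, the conjecture
follows.

For example, take $S_0=J^0$ and $S_1=J^1$ for one function $u(x,y)$,
define $S_2$ by $u_{xx}=u_{yy}=0$, and prolong. The numbers $h_k$ are
$1,2,1,0,0,\ldots$, and the pairs are
\[
  (1,0),\ (1,0),\ (0,1),\ (0,0),\ (0,0),\ \ldots
\]
The first drop records the imposition of the equations. The second records
their failure to be involutive.

\subsection{The main theorem}\label{main}
Say that step $k$ of a prolongation sequence is \emph{settled} if
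$S_{k+1}$ is open in $S_k^{(1)}$ and is involutive at all of its points.
Let $A$ be Ackermann's function:
\[
  A(0,y)=y+1,\quad A(m+1,0)=A(m,1),\quad A(m+1,y+1)=A(m,A(m+1,y)),
\]
and define
\[
  \ell(n,0):=0,\qquad \ell(n,s+1):=A(n,\ell(n,s))-1.
\]
Thus $\ell(1,s)=s$ and $\ell(2,s)=2^{s+1}-2$, while
$\ell(n,1)=1,2,4,12,65532$ for $n=1,\ldots,5$. Throughout the paper,
\[
  L:=\ell(n,s)+1.
\]

\begin{theorem}
Consider $C^\infty$ prolongation sequences over a manifold of dimension
$n+s$.
\begin{enumerate}
\item In an infinite reduced sequence, all but finitely many steps are
  settled.
\item In a reduced sequence of length at least $L$, some step
  $k\le\ell(n,s)$ is settled.
\item There is an infinite reduced sequence, defined by linear equations
  with constant coefficients, in which no step $k<\ell(n,s)$ is settled.
\end{enumerate}
In particular, the Prolongation Conjecture is true.
\end{theorem}

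\noindent The \emph{last} unsettled step cannot be bounded, since one may
impose a new equation at any order.

\subsection{Incompatible systems}\label{dichotomy}
The sequences met in practice are often not reduced, for prolongation
uncovers integrability conditions. Because part (2) of the theorem
concerns finite sequences, it covers this case as well. Put
\[
  N:=L+1+\sum_{k=0}^{L}\dim J^k,
\]
a number depending only on $n$ and $s$.

\begin{theorem}
Let $(S_k)$ be a smooth prolongation sequence of length $N$, reduced or
not. Then, for some $k$ with $1\le k\le L$, there is a non-empty
involutive submanifold $R\subset J^k$ contained in the image of $S_k$. If
the sequence is analytic then so is $R$.
\end{theorem}

For an analytic system, Cartan's procedure is the following. Write
$V_n(\I,\Omega)$ as a countable union of connected analytic submanifolds;
these are the pieces of stage one. Prolong each piece, and split up the
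results in the same way to obtain the pieces of stage two; and so on.

\begin{corollary}
An analytic system has an analytic solution if and only if Cartan's
procedure has a non-empty piece at stage $N$.
\end{corollary}

\subsection{Accounting for all solutions}\label{decomposition}
Cartan's second assertion is that every solution, however singular, is an
ordinary solution of some involutive system derived from the given one.
We prove this for systems that may include inequalities.

Write $J^k(n,s)$ for the Euclidean space of $k$-jets of maps
$\R^n\to\R^s$. A subset of a Euclidean space is \emph{globally
subanalytic} if it is subanalytic in the projective completion. Examples
are the semialgebraic sets, and the subsets of a compact box defined by
finitely many equations and inequalities that are analytic near the box.

\begin{theorem}
Let $\E\subset J^1(n,s)$ be globally subanalytic. Then there are finitely
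many analytic involutive systems $R_1,\ldots,R_m$, of orders between $1$
and $L$, such that:
\begin{enumerate}
\item Every solution of any $R_i$ is a solution of $\E$.
\item Every $C^L$ solution of $\E$ is a solution of some $R_i$ near each
  point of a dense open subset of its domain.
\end{enumerate}
\end{theorem}

This applies to an analytic exterior differential system over any compact
subset of $M$. Indeed, cover that subset with finitely many coordinate
boxes, and select $n$ of the coordinates as independent variables in all
possible ways. The integral elements are then described by conditions
polynomial in the first derivatives, with coefficients analytic near the
box, and such conditions define a globally subanalytic set.

\subsection{Earlier work and limitations}\label{earlier}
The first general proof of Cartan's assertions, under regularity
hypotheses along a formal solution, is Kuranishi's \cite{Kuranishi}; see
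also Matsuda \cite{Matsuda} and, for linear equations, Goldschmidt
\cite{Goldschmidt68}. Malgrange's theorem on generic involutivity
\cite{Malgrange} dispenses with such hypotheses for complex analytic
systems that are polynomial in the derivatives of high order. It gives
involutivity off a hypersurface, over a relatively compact domain, from an
order depending on the system. Theorem \ref{main} differs from it in
allowing smooth equations, arbitrary at every order; in concluding
involutivity at every point; and in its bound. For polynomial systems,
decompositions like that of Theorem \ref{decomposition} go back to Thomas
\cite{Thomas}.

Closest to our method is work in differential algebra. Pierce
\cite{Pierce} showed that a tower of fields with partially defined
commuting derivations, if longer than a bound depending only on the
numbers of variables and the order of the equations, yields a solution in
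a differential field. Gustavson and Le\'on S\'anchez \cite{GL} improved
the bound to one of Ackermann type, using Macaulay's theorem on the growth
of Hilbert functions \cite{Macaulay}. That maximal growth forces
regularity is the idea behind Gotzmann's theorems \cite{Gotzmann}, and the
slowest chains of monomial ideals were found by Moreno Soc\'{\i}as
\cite{Moreno}. We claim no novelty for the commutative algebra. Our
contribution is to turn it into a test for involutivity that mentions no
point of the system (Proposition \ref{test}), and to draw the consequences
above.

There are three limitations. A smooth involutive system need not have
solutions \cite{Lewy}, so that existence statements require analyticity.
Theorem \ref{decomposition} says nothing about a solution off a dense open
set; see \ref{regularity}. Finally, our bound is shown to be sharp only in
Theorem \ref{main}. We do not know the best constants in Theorems
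\ref{dichotomy} and \ref{decomposition}.

\subsection{Paper outline}
Sect.\,\ref{prelim} collects the standard facts that we use. In
Sect.\,\ref{algebra} we generalize the pairs of \ref{two} to any number of
variables and compare Cartan's inequality with Macaulay's. Theorems
\ref{main}, \ref{dichotomy} and \ref{decomposition} are proved in Sections
\ref{reduced}, \ref{nonreduced} and \ref{cells}, respectively. In
Sect.\,\ref{applications} we apply the last of these to isometric
immersions and to the equivalence of $G$-structures. A counting argument
is deferred to Appendix \ref{count}.

\section{Preliminary notions}\label{prelim}
General references are \cite{BCG,Goldschmidt67,Seiler}. Manifolds are
$C^\infty$ unless we say otherwise. All arguments involving immersed
submanifolds are local, and we write them as if the submanifolds were
embedded. In the immersed case `open in' means `mapped by a local
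diffeomorphism into'.

\subsection{Tableaux}\label{tableaux}
Let $T$ and $W$ be vector spaces of dimensions $n$ and $s$. We regard
$\Sym^kT^*\otimes W$ as the space of $W$-valued homogeneous polynomials of
degree $k$ on $T$. A \emph{tableau} of order $k$ is a subspace $g$ of this
space. Its \emph{prolongation} is
\[
  g^{(1)}:=\{\sigma\in\Sym^{k+1}T^*\otimes W\mid
  \partial_v\sigma\in g\text{ for all }v\in T\}.
\]
Given a basis $x_1,\ldots,x_n$ of $T^*$, let $g_{[j]}$ consist of the
elements of $g$ involving only $x_1,\ldots,x_j$. The \emph{Cartan number}
of $g$ is
\[
  c(g):=\min\sum_{j=1}^n\dim g_{[j]},
\]
the minimum being over all bases. It is attained on a Zariski open set of
bases, and so is unchanged by complexification. Since
$\partial_j=\partial/\partial x_j$ maps $(g^{(1)})_{[j]}$ into $g_{[j]}$
with kernel $(g^{(1)})_{[j-1]}$, one has \emph{Cartan's inequality},
\begin{equation}\label{cartan}
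  \dim g^{(1)}\le c(g).
\end{equation}
The tableau is \emph{involutive} if equality holds.

\subsection{Jets and symbols}\label{jets}
We write $\pi$ for each projection $J^{k+1}\to J^k$, and $z_j$ for the
image in $J^j$ of a jet $z$ of higher order. If $z$ is the $(k+1)$-jet of
a submanifold, then $E(z)$ is the tangent space at $\pi(z)$ to the lift of
that submanifold to $J^k$. Consequently,
\begin{equation}\label{planes}
  T\pi(E(z))=E(\pi(z))\qquad(k\ge1).
\end{equation}

Let $k\ge1$ and $y\in J^k$. Take for $T$ the plane $y_1\subset T_{y_0}M$,
and put $W:=T_{y_0}M/T$. The kernel of $T\pi$ at $y$ is
$\Sym^kT^*\otimes W$, and the fibre of $J^{k+1}$ over $y$ is an affine
space modelled on $\Sym^{k+1}T^*\otimes W$. Identifying $E(z)$ with $T$,
one has $E(z+\sigma)=\{v+\partial_v\sigma\mid v\in E(z)\}$.

The \emph{symbol} of a submanifold $S\subset J^k$ at $y$ is the tableau
$g_y:=T_yS\cap\ker T\pi$. By the preceding formula:
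\begin{equation}\label{fibre}
  \text{\em The fibre of $S^{(1)}$ over $y$ is empty or is an affine
  space modelled on $g_y^{(1)}$.}
\end{equation}

The planes $E(z)$ are precisely the integral elements of the contact
system of $J^k$ that project injectively to $TM$. So $S^{(1)}$ is the
space of integral elements of the restriction of this system to $S$, and
prolongation as defined in \ref{sequences} is the usual prolongation of
exterior differential systems.

\subsection{Involutive systems}\label{involutive}
A submanifold $S\subset J^k$, $k\ge1$, is \emph{involutive} if
$S^{(1)}\to S$ is onto, the dimensions of $g_y$ and $g_y^{(1)}$ are
locally constant, and every $g_y$ is involutive. These are the conditions
of Cartan's test for the restricted contact system, which is a linear
Pfaffian system with tableau $g_y$ \cite[Chapter IV]{BCG}. A
\emph{solution} of $S$ is a submanifold of $M$ whose $k$-jets lie in $S$.

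\begin{theorem}[\cite{Goldschmidt67,GS}]
Let $S\subset J^k$ be involutive. Then:
\begin{enumerate}
\item $S^{(1)}$ is a submanifold of $J^{k+1}$ and an affine bundle over
  $S$, and is itself involutive.
\item If $S$ is analytic, then each point of $S$ is the $k$-jet of an
  analytic solution of $S$.
\end{enumerate}
\end{theorem}

\noindent Part (1) combines Goldschmidt's criterion for formal
integrability \cite[Theorem 8.1]{Goldschmidt67}, which holds in the smooth
category, with the fact that an involutive tableau is acyclic and has an
involutive prolongation \cite{GS}. Part (2) is the Cartan--K\"ahler
theorem \cite[Theorem 9.1]{Goldschmidt67}.

\section{The index of a tableau}\label{algebra}
The Cartan number of a symbol varies from point to point. In this section
we bound it by a quantity depending only on the symbol's order and
dimension.

\subsection{The index}\label{index}
Order $\N^n$ lexicographically, and put
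\[
  P_k:=\{(a_0,a_1,\ldots,a_{n-1})\in\N^n\mid a_1+\cdots+a_{n-1}\le k\}.
\]
Notice that $a_0$ is unconstrained and that $P_k\subset P_{k+1}$. The set
$P_k$ is infinite, but each element has only finitely many predecessors in
it.

\begin{definition}
The \emph{index} of an integer $h\ge0$ in order $k$ is the element
$\delta\in P_k$ having exactly $h$ predecessors in $P_k$. We write
$\mu_k(h)$ for the number of predecessors of the same element $\delta$ in
$P_{k+1}$.
\end{definition}

\noindent For $n=2$ the index is the pair in \ref{two}. If $\delta'$
denotes the index of $h'$ in order $k+1$, then evidently
\begin{equation}\label{compare}
  h'\le\mu_k(h)\iff\delta'\le\delta,\qquad
  h'=\mu_k(h)\iff\delta'=\delta.
\end{equation}

\subsection{Lexicographic tableaux}\label{lex}
Fix bases $x_1,\ldots,x_n$ of $T^*$ and $e_0,\ldots,e_{s-1}$ of $W$. Label
the monomial
\[
  x_1^{a_1}\cdots x_{n-1}^{a_{n-1}}x_n^{k-a_1-\cdots-a_{n-1}}
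  \otimes e_{a_0}\in\Sym^kT^*\otimes W
\]
by $(a_0,\ldots,a_{n-1})\in P_k$. For $\delta\in P_k$ with
$\delta\le(s,0,\ldots,0)$, let $\lambda_k(\delta)$ be the tableau spanned
by the monomials of degree $k$ with label less than $\delta$.

\begin{lemma}
$\lambda_k(\delta)^{(1)}=\lambda_{k+1}(\delta)$.
\end{lemma}

\begin{proof}
Both sides are spanned by monomials. Differentiation does not increase the
label of a monomial, so the right-hand side is contained in the left.

Conversely, consider a monomial of degree $k+1$ with label
$\gamma\ge\delta$. We must find a non-zero derivative with label at least
$\delta$. If the monomial involves $x_n$, then $\partial_n$ preserves the
label. Otherwise $\gamma_1+\cdots+\gamma_{n-1}=k+1$, so that
$\gamma\ne\delta$. Let $i$ be the first position at which $\gamma$ and
$\delta$ differ, and let $j\ge1$ be the last position at which $\gamma$ is
non-zero. Then $\gamma_i>\delta_i$ and $j\ge i$. Apply $\partial_j$. The
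new label still exceeds $\delta$, unless $j=i$ and
$\gamma_i=\delta_i+1$. In that case $\delta_1+\cdots+\delta_i=k$, the
remaining entries of $\delta$ vanish, and the new label is $\delta$.
\end{proof}

\subsection{Macaulay's bound}\label{macaulay}
We need Macaulay's theorem in its form for modules, due to Hulett
\cite{Hulett}; see also \cite{Pardue}. Let $F$ be a finitely generated
free module, with an ordered basis in degree zero, over a polynomial ring
of characteristic zero. Order the monomials of $F$ of a given degree first
by basis element, and then lexicographically.

\begin{theorem}[\cite{Macaulay,Hulett}]
Every graded submodule of $F$ has the same Hilbert function as a submodule
that is spanned, in each degree, by the largest monomials of that degree.
\end{theorem}

\begin{corollary}
A tableau $g$ of order $k$ and dimension $h$ satisfies
$\dim g^{(1)}\le\mu_k(h)$.
\end{corollary}

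\begin{proof}
Take $F=\Sym T\otimes W^*$, whose component $F_k$ is dual to
$\Sym^kT^*\otimes W$. Multiplication by $v\in T$ is dual to $\partial_v$,
so the annihilator of $g^{(1)}$ is $T\cdot g^\perp$. Apply the theorem to
the submodule generated by $g^\perp$. The resulting submodule $G$ has
$G_k=\lambda_k(\delta)^\perp$, where $\delta$ is the index of $h$. Hence
\[
  \dim T\cdot g^\perp=\dim G_{k+1}\ge
  \dim T\cdot\lambda_k(\delta)^\perp.
\]
That is, $\dim g^{(1)}\le\dim\lambda_k(\delta)^{(1)}$, and the last number
is $\mu_k(h)$, by Lemma \ref{lex}.
\end{proof}

\subsection{Cartan's bound lies below Macaulay's}\label{sandwich}
We now have two upper bounds for $\dim g^{(1)}$. They are compared by
degenerating $g$ to a Borel-fixed tableau, a device familiar from the
theory of Hilbert schemes \cite{Hartshorne}.

\begin{proposition}
A tableau $g$ of order $k\ge1$ and dimension $h$ satisfies
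\[
  \dim g^{(1)}\le c(g)\le\mu_k(h).
\]
\end{proposition}

\begin{proof}
The first inequality is \eqref{cartan}. For the second, complexify, fix
bases as in \ref{lex}, and let $Z$ be the closure of the
$\GL(T)\times\GL(W)$-orbit of $g$ in the Grassmannian of $h$-dimensional
tableaux. The inequality
\begin{equation}\label{closed}
  \sum_{j=1}^n\dim g'_{[j]}\ge c(g)
\end{equation}
holds for all $g'$ in the orbit, by the definition of $c(g)$. Being a
closed condition, it holds for all $g'\in Z$.

Consider the connected solvable group generated by the diagonal matrices
in both factors and the substitutions $x_i\mapsto x_i+tx_j$, $i<j$. By
Borel's fixed point theorem, it fixes some $g'$ in the projective variety
$Z$. Distinct monomials have distinct weights, so $g'$ is spanned by
monomials. Moreover, $x_j\partial_i\,g'\subset g'$ whenever $i\le j$.

Let $m$ be a monomial in $g'_{[j]}$. For $i>j$ we have
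$\partial_i(x_jm)=0$. For $i\le j$, the derivative $\partial_i(x_jm)$ is a
combination of $m$ and $x_j\partial_im$, and so lies in $g'$. Thus
$x_jm\in(g')^{(1)}$. The pair $(j,m)$ can be recovered from $x_jm$,
because $x_j$ is the last variable occurring in it. Therefore
\[
  \sum_{j=1}^n\dim g'_{[j]}\le\dim\,(g')^{(1)}\le\mu_k(h),
\]
by Corollary \ref{macaulay}. Now use \eqref{closed}.
\end{proof}

\section{Reduced sequences}\label{reduced}
In this section $(S_k)$ is a reduced prolongation sequence. The integers
$h_k$ are defined by \eqref{hk}, and $\delta_k\in P_k$ is the index of
$h_k$ in order $k$.

\subsection{A numerical test for involutivity}\label{test}
\begin{proposition}
One has $\delta_{k+1}\le\delta_k$. If $\delta_{k+1}=\delta_k$, then step
$k$ is settled.
\end{proposition}

\begin{proof}
Suppose first that $k\ge1$. Because $S_k\to S_{k-1}$ is a submersion, the
symbol $g_y$ has dimension $h_k$ at every $y\in S_k$. Because
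$S_{k+1}\to S_k$ is a submersion, its image $U$ is open and non-empty, and
its fibre over any $y\in U$ is a manifold of dimension $h_{k+1}$. This
fibre is immersed in that of $S_k^{(1)}$. By \eqref{fibre} and Proposition
\ref{sandwich},
\begin{equation}\label{chain}
  h_{k+1}\le\dim g_y^{(1)}\le c(g_y)\le\mu_k(h_k);\qquad y\in U.
\end{equation}
So $\delta_{k+1}\le\delta_k$, by \eqref{compare}.

If $\delta_{k+1}=\delta_k$, then the outer terms of \eqref{chain}, which
do not depend on $y$, are equal. For all $y\in U$, the symbol $g_y$ is
then involutive and $\dim g_y^{(1)}=h_{k+1}$. Also $U^{(1)}\to U$ is onto,
since $S_{k+1}\subset U^{(1)}$. So $U$ is involutive. By Theorem
\ref{involutive}, $U^{(1)}$ is an involutive manifold of dimension
$\dim S_k+h_{k+1}=\dim S_{k+1}$. It follows that $S_{k+1}$ is open in
$U^{(1)}$, which is open in $S_k^{(1)}$. An open subset of an involutive
system being involutive, step $k$ is settled.

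Now let $k=0$. The fibres of $S_0^{(1)}\to S_0$ are Grassmannians of
dimension $nh_0$, while $\delta_0=(h_0,0,\ldots,0)$ and
$\mu_0(h_0)=nh_0$. So $\delta_1\le\delta_0$. In the case of equality $S_1$
is open in $S_0^{(1)}$, the manifold of all $n$-planes tangent to $S_0$.
This is involutive: each such plane is tangent to a submanifold of $S_0$,
and the symbol has the form $T^*\otimes W_0$ with $\dim W_0=h_0$.
\end{proof}

\subsection{Proof of parts (1) and (2) of Theorem \ref{main}}\label{proof}
The lexicographic order on $\N^n$ is a well-ordering. The non-increasing
sequence $(\delta_k)$ is therefore eventually constant, and part (1)
follows from Proposition \ref{test}.

For part (2) we compare $(\delta_k)$ with the sequence that decreases as
slowly as possible. Put $\epsilon_0:=(s,0,\ldots,0)$ and, for as long as
$\epsilon_k\ne0$, let $\epsilon_{k+1}$ be the largest element of $P_{k+1}$
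less than $\epsilon_k$. The following is proved in Appendix \ref{count}.

\begin{lemma}
The sequence $(\epsilon_k)$ reaches $0$ at $k=\ell(n,s)$.
\end{lemma}

Write $\ell=\ell(n,s)$ and suppose no step $k\le\ell$ is settled. Then
$\delta_0>\delta_1>\cdots>\delta_{\ell+1}$. We have
$\delta_0\le\epsilon_0$. If $\delta_k\le\epsilon_k$ and $k<\ell$, then
$\delta_{k+1}$ is an element of $P_{k+1}$ less than $\epsilon_k$, whence
$\delta_{k+1}\le\epsilon_{k+1}$. By induction $\delta_\ell=0$,
contradicting $\delta_{\ell+1}<\delta_\ell$.\qed

\begin{remark}
Suppose each $S_k$ is connected and embedded, and each $S_{k+1}$ is closed
in $S_k^{(1)}$. For large $k$ the space $S_k^{(1)}$ is an affine bundle
over $S_k$, hence connected, and so $S_{k+1}=S_k^{(1)}$. The compatible
points $y_k$ required by the classical argument thus exist after all.
\end{remark}

\subsection{Proof of part (3) of Theorem \ref{main}}\label{sharp}
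Put $\epsilon_k:=0$ for $k>\ell(n,s)$. Let $S_k\subset J^k(n,s)$ consist
of the jets whose Taylor coefficient of degree $j$ lies in
$\lambda_j(\epsilon_j)$, for every $j\le k$. Then $S_k^{(1)}$ consists of
the jets over $S_k$ whose coefficient of degree $j+1$ lies in
$\lambda_j(\epsilon_j)^{(1)}$, for every $j\le k$. By Lemma \ref{lex},
\[
  \lambda_j(\epsilon_j)^{(1)}=\lambda_{j+1}(\epsilon_j)\supset
  \lambda_{j+1}(\epsilon_{j+1}),
\]
and the inclusion has codimension one if $j<\ell(n,s)$. So $(S_k)$ is a
reduced prolongation sequence, for $\I=0$, in which $S_{k+1}$ is a
hypersurface in $S_k^{(1)}$ for all $k<\ell(n,s)$.\qed

\section{Sequences that are not reduced}\label{nonreduced}
We extract a reduced sequence of length $L$ from an arbitrary one of
length $N$ by projecting down from a suitable stage.

\subsection{Proof of Theorem \ref{dichotomy}}
For $L\le j\le N$ and $y\in S_j$, let $r_k(y)$ be the rank at $y$ of the
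projection $S_j\to J^k$. Put
\[
  r(y):=\sum_{k=0}^Lr_k(y),\qquad \rho_j:=\max_{y\in S_j}r(y).
\]
The projection $S_{j+1}\to J^k$ factors through $S_j$, so
$r_k(z)\le r_k(\pi(z))$ for $z\in S_{j+1}$. Hence
\[
  \sum_{k=0}^L\dim J^k\ge\rho_L\ge\rho_{L+1}\ge\cdots\ge\rho_N\ge0.
\]
By the choice of $N$, there is some $j$ with $\rho_j=\rho_{j+1}$.

Choose $z\in S_{j+1}$ with $r(z)=\rho_{j+1}$ and put $y:=\pi(z)$. Then
$r(y)=\rho_j$ and $r_k(y)=r_k(z)$ for all $k\le L$. Each $r_k$ is lower
semicontinuous and their sum is maximal at $y$ and at $z$, so each is
constant near these points. By the constant rank theorem, the germ of
$S_j$ at $y$ is mapped submersively onto a germ of submanifold
$R_k\subset J^k$. The germ of $S_{j+1}$ at $z$ is mapped into $R_k$ with
the same rank, hence submersively also. Evidently $R_{k+1}\to R_k$ is a
submersion, and $R_k$ lies in the image of $S_k$.

Let $z'\in S_{j+1}$ be close to $z$, and let $k<L$. The plane $E(z')$ is
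tangent to $S_j$. Projecting to $J^k$ and using \eqref{planes}, we find
that $E(z'_{k+1})$ is tangent to $R_k$. The points $z'_{k+1}$ fill out the
germ $R_{k+1}$, so $R_{k+1}\subset R_k^{(1)}$. Suitable representatives of
$R_0,\ldots,R_L$ therefore form a reduced prolongation sequence, analytic
if $(S_k)$ is. By Theorem \ref{main}(2), one of $R_1,\ldots,R_L$ is
involutive.\qed

\subsection{Proof of Corollary \ref{dichotomy}}
A non-empty piece of stage $N$ and its ancestors form an analytic
prolongation sequence of length $N$, with $S_0=M$. The involutive system
$R$ delivered by Theorem \ref{dichotomy} has an analytic solution, by
Theorem \ref{involutive}. Since $R$ projects into
$S_1\subset V_n(\I,\Omega)$, this is a solution of $(\I,\Omega)$.

Conversely, the $1$-jets of a solution lie in the union of the pieces of
stage one, which are $\sigma$-compact and countable in number. By Baire's
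theorem, some open part of the solution has its $1$-jets in a single piece
$S_1$. Its $2$-jets then lie in $S_1^{(1)}$, and we may repeat the
argument. So every stage has a non-empty piece.\qed

\section{Decomposition into involutive systems}\label{cells}
Order the coordinates of $J^L(n,s)$ with the independent variables first,
followed by the derivatives in increasing order. The projections to the
spaces $J^k(n,s)$ then forget final coordinates, and the cells of
o-minimal geometry furnish towers of submersions.

\subsection{Analytic cells}\label{celldef}
Cells are defined by induction, $\R^0$ being one. An \emph{analytic cell}
in $\R^{d+1}$ is either the graph of a function on an analytic cell in
$\R^d$, or the region strictly between two such graphs, one lying below
the other. The functions are analytic with globally subanalytic graphs,
and in the second case may also be $\pm\infty$. A cell is thus a
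connected, locally closed, analytic submanifold, and forgetting final
coordinates maps it submersively onto a cell.

We use the following facts \cite{DM94,DM96}. Any set defined by a
first-order formula in terms of globally subanalytic sets is globally
subanalytic. Every globally subanalytic set is a finite disjoint union of
analytic cells, and its dimension is the largest of theirs. A globally
subanalytic subset of a cell $C$, with empty interior in $C$, has smaller
dimension than $C$.

\subsection{Good cells}\label{good}
For an analytic cell $C\subset J^L(n,s)$, let $C_k$ denote its image in
$J^k(n,s)$, and put
\[
  C^\flat:=\{z\in C\mid E(z_{k+1})\text{ is tangent to }C_k
  \text{ for all }k<L\}.
\]
Call $C$ \emph{good} if $C^\flat=C$.

\begin{lemma}
Let $C$ be an analytic cell.
\begin{enumerate}
\item If $C$ is good, then one of $C_1,\ldots,C_L$ is involutive.
\item If $C$ is not good, then $C^\flat$ is globally subanalytic and
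  $\dim C^\flat<\dim C$.
\item If the $L$-jets of a $C^L$ map $f$, defined on an open set, all lie
  in $C$, then they lie in $C^\flat$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $C$ is good, then $C_0,\ldots,C_L$ is a reduced prolongation sequence
for $\I=0$, and (1) follows from Theorem \ref{main}(2). Tangency is
expressed by a first-order formula, so $C^\flat$ is globally subanalytic.
It is also defined, near each point of the connected manifold $C$, by
analytic equations. So it is either all of $C$ or has empty interior,
proving (2). For (3), note that when $k<L$ the $k$-jet extension of $f$ is
a $C^1$ map into $C_k$, whose differential at $x$ has image
$E(j^{k+1}f(x))$.
\end{proof}

\subsection{Proof of Theorem \ref{decomposition}}
We claim that every globally subanalytic set $X\subset J^L(n,s)$ contains
finitely many good cells with the following property: if $f$ is a $C^L$
map whose $L$-jets lie in $X$ then, near each point of a dense open subset
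of its domain, its $L$-jets lie in one of these cells.

We argue by induction on $\dim X$, the case $X=\emptyset$ being trivial.
Partition $X$ into finitely many analytic cells $C$. Retain the good ones.
For each of the others, apply the inductive hypothesis to $C^\flat$, as
Lemma \ref{good}(2) permits. This produces a finite list of good cells,
independent of $f$.

The sets $\{x\mid j^Lf(x)\in C\}$ are locally closed, are finite in
number, and cover the domain of $f$. A locally closed set with empty
interior is nowhere dense, so the union of their interiors is dense. On
the interior belonging to a good cell there is nothing to prove. On the
interior belonging to any other cell $C$, the $L$-jets of $f$ lie in
$C^\flat$, by Lemma \ref{good}(3), and the inductive hypothesis applies.
This proves the claim.

Now take for $X$ the preimage of $\E$. For each good cell $C$ in the list
select an involutive $C_k$, using Lemma \ref{good}(1). These are the
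systems $R_i$. Part (1) of the theorem holds because $C_1\subset\E$, and
part (2) is the claim.\qed

\section{Application: finitely differentiable solutions}
\label{applications}

\subsection{From $C^L$ to analytic}\label{regularity}
\begin{theorem}
Let $\E\subset J^1(n,s)$ be defined, near each of its points, by finitely
many analytic equations and inequalities. Let $f$ be a solution of class
$C^r$, where $L\le r\le\infty$. Then there is a dense open subset $U$ of
the domain of $f$ with the following property. For each $x\in U$, and each
finite $q\le r$, some analytic solution defined near $x$ has the same
$q$-jet at $x$ as $f$.
\end{theorem}

\begin{proof}
The assertion is local and the $1$-jet of $f$ is continuous, so we may
replace $\E$ by its intersection with a small box, which is globally
subanalytic. By Theorem \ref{decomposition}, near each point $x$ of a
dense open set, $f$ solves an analytic involutive system $R$ of order
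$k\le L$, all of whose solutions solve $\E$. We may assume $q\ge k$. The
$q$-jet of $f$ at $x$ lies in the $(q-k)$th prolongation of $R$. By
Theorem \ref{involutive}, this prolongation is involutive, and the jet is
that of an analytic solution.
\end{proof}

One cannot take $U$ to be the whole domain. Euler's equation $x^2u'=u-x$
has smooth solutions near $x=0$, but their Taylor series
$\sum_{k\ge1}(k-1)!\,x^k$ diverges.

\subsection{Isometric immersions}
By the theorem of Nash and Kuiper \cite{Nash,Kuiper}, every Riemannian
$n$-manifold has local $C^1$ isometric immersions in $\R^{n+1}$, whatever
the Gauss and Codazzi equations may say. Theorem \ref{regularity}, applied
to the equations $\partial_if\cdot\partial_jf=g_{ij}$, shows that in any
codimension such behaviour ceases at a degree of differentiability that is
independent of the metric:

\begin{corollary}
If an analytic Riemannian $n$-manifold has an isometric immersion in
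$\R^s$ of class $C^{\ell(n,s)+1}$, then it has analytic isometric
immersions in $\R^s$ near each point of a dense open subset.
\end{corollary}

\subsection{The equivalence of $G$-structures}
Let $G\subset\GL(n,\R)$ be a closed subgroup. A diffeomorphism is an
equivalence between two analytic $G$-structures if and only if its
Jacobian matrix, with respect to local analytic sections of the
structures, lies in $G$. This is an analytic condition on its $1$-jets,
with $s=n$. Whence:

\begin{corollary}
Let $\phi$ be an equivalence of class $C^{\ell(n,n)+1}$ between analytic
$G$-structures on $n$-manifolds. Then for each point $x$ of a dense open
set there is an analytic local equivalence with the same $1$-jet at $x$ as
$\phi$.
\end{corollary}

\noindent The structures may be intransitive and of infinite type, and the
differentiability required does not depend on $G$.

\appendix
\section{The slowest descent}\label{count}
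We prove Lemma \ref{proof}. The computation is that of Moreno Soc\'{\i}as
\cite{Moreno}, in our notation. Write $A_m:=A(m,\,\cdot\,)$, so that
$A_1(y)=y+2$ and $A_{m+1}(y)=A_m^{y+1}(1)$, the exponent denoting
iteration.

If $\epsilon_k=(a_0,\ldots,a_{n-1})$, call
$y:=k+1-(a_1+\cdots+a_{n-1})$ its \emph{slack}. Let $a_i$ be the last
non-zero entry. To obtain $\epsilon_{k+1}$ one lowers $a_i$ by one and, if
$i<n-1$, makes $a_{i+1}$ as large as membership of $P_{k+1}$ allows. The
new slack is then $1$.

Suppose $i\ge1$. We claim that the sequence later reaches
\[
  (a_0,\ldots,a_{i-1},a_i-1,0,\ldots,0),
\]
and does so with slack $A_{n-i}(y)$. For $i=n-1$ this takes one step, and
the slack becomes $y+2=A_1(y)$. For $i<n-1$, the next term has entry $y+1$
in position $i+1$, and slack $1$. By descending induction on $i$, removing
this entry one unit at a time changes the slack to
$A_{n-i-1}^{y+1}(1)=A_{n-i}(y)$, as claimed.

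Now suppose $\epsilon_k=(a_0,0,\ldots,0)$, with $a_0>0$, and let $n\ge2$.
The next term is $(a_0-1,k+1,0,\ldots,0)$, with slack $1$. By the claim,
the sequence reaches $(a_0-1,0,\ldots,0)$ with slack
$A_{n-1}^{k+1}(1)=A(n,k)$, that is, at time $A(n,k)-1$. For $n=1$ it does
so at time $k+1$, which is again $A(n,k)-1$. Starting from $k=0$ and
repeating $s$ times, we arrive at $0$ at time $\ell(n,s)$.\qed

\end{document}
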